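\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde O}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\bl}{\bar\ell}
\newcommand{\bg}{\bar g}

\title{Nested Dissection with Reservations:\\
Deterministic Nearly-Linear Time Min-Cost Flow\\ on All Separable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm for minimum-cost flow that runs in $\Ot(m\log M)$ time on every class of graphs with efficiently computable separators of size $O(m^{\alpha})$, for any fixed $\alpha<1$. Here $M$ bounds the integer costs, capacities and demands. Dong et al.\ (SODA 2022) reached this running time for $\alpha\le 1/2$, using randomization. For larger $\alpha$, and for deterministic algorithms even on planar graphs, the best known bound was the general $m^{1+o(1)}$.

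The algorithm runs an $\ell_1$ interior point method on all levels of a nested dissection at once. Each piece offers its parent a few shortcut edges whose capacity is permanently reserved inside the piece. Shortcuts change so rarely that data structures with subpolynomial overhead can be used at every level, at polylogarithmic total cost per edge.

Separators of size $m/2^{(\log m)^{0.999}}$ suffice. The method also gives a deterministic $\Ot(n^2\log M)$ bound for arbitrary graphs.
\end{abstract}

\section{Introduction}

Minimum-cost flow can be solved in $m^{1+o(1)}$ time on any graph \cite{CKL22}. Whether the $m^{o(1)}$ factor can be replaced by a polylogarithm is open. For sparse graphs, the main positive result is due to Dong, Gao, Goranci, Lee, Peng, Sachdeva and Ye \cite{DGG22}. Their randomized algorithm takes $\Ot(n\log M)$ expected time on planar graphs. On graphs with separators of size $O(m^\alpha)$ it takes $\Ot((m+m^{1/2+\alpha})\log M)$, which is nearly linear only for $\alpha\le1/2$. We remove both the randomization and the restriction on $\alpha$.

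Call a subgraph-closed class of graphs \emph{weakly separable} if, for some constant $b<1$, the edges of any member with $k\ge2$ edges can be split into two sets of at most $bk$ edges each that share only $O\big(k/2^{(\log k)^{0.999}}\big)$ vertices.

\begin{theorem}[Main result]\label{thm:main}
Let $\mathcal C$ be a weakly separable class whose splits can be computed deterministically in time $T(k)$, with $T$ convex. Let $G$ be a directed graph with $m$ edges whose underlying graph is in $\mathcal C$. Suppose its demands, capacities and costs are integers of absolute value at most $M$. Then a minimum-cost flow can be computed deterministically in $\Ot(m\log M+T(m))$ time.
\end{theorem}

\begin{corollary}\label{cor:classes}
Theorem~\ref{thm:main} applies to every $\alpha$-separable class with $\alpha<1$. In particular, min-cost flow takes deterministic $\Ot(m\log M)$ time on planar graphs, on graphs excluding a fixed minor, and on subgraphs of grids of fixed dimension given with coordinates.
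\end{corollary}

The algorithm needs only a nested partition of the edges with small total boundary. Complete graphs have such a partition too.

\begin{theorem}\label{thm:dense}
On any directed graph with $n$ vertices and no parallel edges, a minimum-cost flow can be computed deterministically in $\Ot(n^2\log M)$ time.
\end{theorem}

Throughout, $\Ot$ hides powers of $\log m$, which are large and not optimized. Arithmetic operations have unit cost.

The statement one would most like is Theorem~\ref{thm:main} for all graphs, and we do not prove it. Every graph has separators of size $O(m)$, so our hypothesis asks only for a subpolynomial saving. It does, however, exclude sparse expanders, and for those we obtain nothing new.

\subsection{Previous work}

The table lists the closest results, for polynomially bounded data and with any decomposition given.

\begin{center}
\begin{tabular}{|l|l|l|l|}
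\hline
Graphs & Time & Deterministic & Reference\\ \hline\hline
General & $m^{1+o(1)}$ & no & \cite{CKL22}\\
General & $m^{1+o(1)}$ & yes & \cite{B23,CKL24,KMPS26}\\
General & $\Ot(m+n^{3/2})$ & no & \cite{B21}\\
Planar & $\Ot(n)$ & no & \cite{DGG22}\\
$\alpha$-separable & $\Ot(m+m^{1/2+\alpha})$ & no & \cite{DGG22}\\
Treewidth $\tau$ & $\Ot(m\sqrt\tau)$ & no & \cite{DY23}\\ \hline
Planar; $\alpha$-separable, $\alpha<1$ & $\Ot(m)$ & yes & this paper\\
General & $\Ot(n^2)$ & yes & this paper\\ \hline
\end{tabular}
\end{center}

On three-dimensional grids, for example, \cite{DGG22} gives $\Ot(m^{7/6})$, so the general almost-linear bound was the best available. A recent combinatorial algorithm for general graphs takes $n^{2+o(1)}$ time \cite{HJS26}.

\subsection{Challenges}

The algorithm of \cite{DGG22} touches the top separator in each of its $\sqrt m$ iterations. This is the source of the exponent $1/2+\alpha$.

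The $\ell_1$ interior point method of \cite{CKL22} instead makes $\Ot(m)$ small changes to a dynamic graph. The data structures that process them lose a factor $N^{o(1)}$ on a graph of size $N$. On a small piece of a dissection this loss is harmless. But a change inside a piece can alter the distances between its boundary vertices. It must then be passed to the parent, and eventually to the root, where it costs $m^{o(1)}$. So a piece has to send its parent far fewer \emph{updates} than it receives. Making its summary small is not enough.

\subsection{Our approaches}

\paragraph{Technique 1: Shortcuts that own their capacity.}
A piece summarizes itself by \emph{shortcuts} between boundary vertices. A shortcut is a real edge with an exact linear cost, backed by capacity that is reserved along paths inside the piece and never returned. Nothing that happens later inside the piece can invalidate it. It carries a barrier of large weight $\omega$. It needs replacing only when that barrier has stored $\omega$ units of potential, which are then released to pay for the replacement.

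\paragraph{Technique 2: Collecting capacity in tokens.}
A short path may be too thin to back a shortcut. We therefore reserve capacity in small \emph{tokens}, stored in $K$ graphs of high girth on the boundary. Once two vertices are close in all $K$ graphs, we join one path from each into a shortcut. Reservations make a bottleneck look longer, so either a shortcut gets built or the need for it goes away. The girth bound limits the number of unused tokens, however often the bottleneck moves.

\paragraph{Technique 3: One potential for all levels.}
All levels decrease a single potential, which has a total budget of $\Ot(m)$. Level $i$ works in units of $\omega_i$ and so sees about $m/\omega_i$ events. The weights grow fast enough to absorb the overhead of the data structures. Errors compound across levels, but only the upper levels need finer accuracy, and they can afford it.

\medskip
Several ingredients are borrowed. Steps along min-ratio cycles with lazily updated lengths come from \cite{CKL22}, and the dynamic data structures from \cite{CKL24,KMP24}. Greedy high-girth graphs are from \cite{ADD93}, and their low recourse was observed in \cite{BSS22}. Withdrawing overused edges follows the dynamic spanner of \cite{CKL24}. The $K$ layers resemble spanner bundles \cite{KX16}. Pricing reservations by congestion is standard in online routing \cite{AAP93}, and its effect here is similar to raising barrier weights \cite{Mad13,LS14}. Shortcuts play the role of columns in Dantzig--Wolfe decomposition \cite{DW60}. Section~\ref{sec:large} contracts abundant edges in the spirit of \cite{Orl93}.

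\section{Overview}

\subsection{Hierarchies}

From now on $m$ is an upper bound on the number of edges and exceeds a large constant. Logarithms are binary. Put
\[
\gamma_0=\log^2m,\qquad \gamma_{i+1}=\gamma_i^{3/2},\qquad r_i=2^{(\log\gamma_i)^{1.003}},
\]
\[
\omega_0=1,\qquad \omega_i=2^{\lceil300\log\gamma_i\rceil}\quad(i\ge1).
\]
Let $d$ be the least index with $r_d\ge m$. Then $d=O(\log\log m)$, $r_d\le m^2$ and $r_0r_1\cdots r_d=m^{O(1)}$. Also, $r_i$ exceeds any fixed power of $\gamma_i$.

\begin{definition}
A \emph{hierarchy of order $m$} is a sequence $\cP_0,\dots,\cP_d=\{E\}$ of partitions of the edge set into \emph{pieces}, each partition refining the next. The \emph{boundary} $\partial P$ of a piece $P$ is the set of vertices incident both to an edge in $P$ and to an edge outside $P$. For all $i$ we require
\[
|P|\le r_i\ \ (P\in\cP_i),\qquad |\cP_i|\le1+\frac m{\sqrt{r_i}},\qquad b_i:=\sum_{P\in\cP_i}|\partial P|\le\frac m{\omega_{i+1}}.
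\]
The hierarchy is \emph{roomy} if moreover $|E|\le m/\log^2m$, $|P|\le r_i/\log^2m$ and $b_i\le m/(5\omega_{i+1})$.
\end{definition}

\begin{lemma}[Section~\ref{sec:hier}]\label{lem:hier}
For a graph as in Theorem~\ref{thm:main}, a roomy hierarchy of order $\Ot(|E|)$ can be computed in $\Ot(|E|+T(|E|))$ time. For a graph as in Theorem~\ref{thm:dense}, one of order $\Ot(n^2)$ can be computed in $\Ot(n^2)$ time.
\end{lemma}

\subsection{One phase}

Consider min-cost circulation with constraints $0\le f\le u$. Let $B$ be the edge-vertex incidence matrix. Costs $c$ and $c-By$ are \emph{equivalent}: they agree on all circulations. The duality gap
\[
\gap(f,c)=\sum_e\max_{0\le t\le u_e}c_e(f_e-t)
\]
bounds the suboptimality of $f$.

\begin{theorem}[Sections~\ref{sec:network}--\ref{sec:analysis}]\label{thm:phase}
Suppose we are given a hierarchy of order $m$, capacities and costs bounded by $m^{O(1)}$, and a circulation $x^0$ at distance at least $m^{-O(1)}$ from all its bounds. Let $\Gamma=\gap(x^0,c)\ge1/2$. In deterministic $\Ot(m)$ time we can compute a feasible circulation $f$ and equivalent costs $c'$ with
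\[
\gap(f,c')\le(1-1/\gamma_0)\Gamma .
\]
Moreover $\|c'\|_\infty\le\|c\|_\infty+\Gamma m^{O(1)}$, with an exponent that does not depend on $c$.
\end{theorem}

\subsection{Large numbers}

\begin{theorem}[Section~\ref{sec:large}]\label{thm:large}
Given a roomy hierarchy of order $m$, min-cost flow with integer data bounded by $M$ reduces to $O(\log m\cdot\log(mM))$ min-cost circulation problems, with $\Ot(m)$ additional time for each. Each problem has at most $m$ edges, integer data bounded by $m^{O(1)}$, and a hierarchy of order $m$.
\end{theorem}

\subsection{Main proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:dense}]
By Lemma~\ref{lem:hier} and Theorem~\ref{thm:large}, it suffices to solve one polynomially bounded circulation problem with a hierarchy in $\Ot(m)$ time.

Delete the edges of capacity zero, and then those on no directed cycle. In each strong component fix an in-tree and an out-tree with a common root. Close every edge into a directed walk through the root, and send $1/(4m)$ units along each such walk. This takes linear time and gives a circulation $f^\circ$ at distance at least $1/(4m)$ from all bounds.

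Start with $f=0$. While $\gap(f,c)\ge1$, apply Theorem~\ref{thm:phase} to $x^0=(1-\delta)f+\delta f^\circ$. Here $\delta=m^{-O(1)}$ is chosen so that mixing changes the cost, and hence the gap, by at most $1/m$. After $O(\gamma_0\log m)$ phases the gap is below $1$, and the costs stay polynomially bounded throughout. Round $f$ to an integral circulation of no greater cost \cite{KP15}. By integrality it is optimal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
For $\alpha<1$ we have $k^\alpha=O(k/2^{(\log k)^{0.999}})$. Deterministic linear-time separators are given in \cite{LT79} for planar graphs and in \cite{RW09} for minor-free graphs; weighting vertices by degree balances the edges. In a grid, an axis-parallel cut of size $O(k^{1-1/\dim})$ is found by sorting.
\end{proof}

\section{Preliminaries}

Walks may traverse edges in either direction. For a walk $W$, a gradient sum $g(W)$ or cost $c(W)$ is signed by direction, and the length $\ell(W)$ counts edges with multiplicity. If $g(C)\ge-\eta\ell(C)$ for all simple cycles $C$, then the same holds for all closed walks.

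A \emph{flat forest} of congestion $\chi$ over a graph is a forest whose vertices are copies of vertices of the graph. Each forest edge is a copy of a corresponding graph edge, or joins two copies of one vertex and has length zero. Each graph edge has at most $\chi$ copies.

The next three data structures are deterministic. They take a graph of size $n$ with polynomially bounded lengths and gradients. For some
\[
\chi=\exp\big(O(\log^{167/168}n\,\log\log n)\big),
\]
they are initialized in time $n\chi$ and process each edge insertion or deletion in amortized time $\chi$. Their forests are maintained explicitly within this time. We restart an instance whenever the number of updates reaches its size at the last start, which preserves these bounds.

\begin{theorem}[Min-ratio cycle {\cite[Section 3]{CKL24}}]\label{thm:mrc}
One can maintain a flat forest of congestion $\chi$ and, after each update, output a closed walk $W$ with
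\[
\frac{g(W)}{\ell(W)}\le\frac1\chi\,\min_C\frac{g(C)}{\ell(C)} .
\]
The walk is given as at most $\chi$ forest paths and $\chi$ further edges, and its length is measured along this representation.
\end{theorem}

\begin{theorem}[Forest cover \cite{CKL24}]\label{thm:cover}
For a bounded-degree graph and a parameter $D$, one can maintain a flat forest of congestion $\chi$ in which any two vertices at distance at most $D$ have copies at distance at most $\chi D$.
\end{theorem}

This is the fully dynamic sparse neighborhood cover of \cite{CKL24}, with its low-diameter trees viewed as one forest. To remove the degree bound, we replace each vertex by a path of ports joined by edges of negligible length, adding a port whenever an edge arrives.

\begin{theorem}[Distance oracle \cite{KMP24}]\label{thm:oracle}
One can answer distance queries with an estimate between the distance and $\chi$ times the distance, in time $\chi$. One can also report a $\chi$-approximate shortest path, in polylogarithmic time per edge.
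\end{theorem}

We store every flat forest in dynamic trees \cite{ST83}. In logarithmic time these sum values along a path, add an amount along a path, and find an edge whose accumulated amount has reached its threshold; see also \cite{CKL22}. Finally, shortest paths with polynomially bounded integer weights and no negative cycle can be computed deterministically in $\Ot(m)$ time \cite{HJS25,Li25}.

\section{Networks with reservations}\label{sec:network}

A phase works on a growing \emph{network}. Each edge $e$ has a level, a cost $c_e$, an interval of half-width $w_e$, a flow $x_e$ inside that interval, and a \emph{load} $\rho_e\ge0$. Let $s_e^-$ and $s_e^+$ be the distances from $x_e$ to the lower and upper ends of the interval, and let $s_e=\min(s_e^-,s_e^+)$. An edge of level $i$ has weight $\omega_e=\omega_i$. Edges are \emph{live} or \emph{frozen}.

Initially the network consists of the original edges. They have level $0$, interval $[0,u_e]$, flow $x^0_e$ and load $s_e/2$, and they always remain live. There are four operations.
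\begin{enumerate}
\item \emph{Step.} Send flow around a closed walk of live edges.
\item \emph{Reserve a token} of value $\nu$ along a walk $W$ of live level-$i$ edges. This adds $4\nu$ to the load of an edge each time $W$ traverses it. The token has the endpoints of $W$ and cost $c(W)$.
\item \emph{Create a shortcut.} Take $K$ paths between the same two vertices, made of distinct unused level-$i$ tokens of one value $\nu$, and mark these tokens as used. Add an edge of level $i+1$ between the two vertices, with interval $[-K\nu,K\nu]$ and with flow and load $0$. Its cost is the average cost of the $K$ paths.
\item \emph{Freeze} a shortcut. Its flow and load never change again.
\end{enumerate}
The vector $x$ is always a circulation on the whole network. Call the network \emph{safe} if $s_e>0$ and $\rho_e\le2s_e$ for every edge.

\begin{lemma}[Realization]\label{lem:real}
For a safe network there is a circulation $f$ on the original edges with $|f_e-x_e|\le s_e/2$, whose cost equals the total cost $c^\top x$ of the network.
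\end{lemma}

\begin{proof}
Eliminate the levels from the top down. Suppose each level-$(i+1)$ edge $a$ carries a flow $f_a$ within its interval. Send $f_a/K$ along each of its $K$ token paths instead, and send the flow of each token along its walk. This preserves conservation and cost. A token of value $\nu$ carries at most $\nu$. So the flow on a level-$i$ edge changes by at most $\rho_e/4\le s_e/2$, and stays within its interval.
\end{proof}

Put $p=\lceil4\log m\rceil$ and $\mu=\Gamma/(m\gamma_0^2)$. The potential is
\[
\Phi=\frac{c^\top x-c^\top x^0}{\mu}+\sum_{e\text{ live}}\phi_e,\qquad
\phi_e=\omega_e\sum_{\pm}\Big(\ln\frac{w_e}{s_e^\pm}+\Big(\frac{\rho_e}{s_e^\pm}\Big)^p\Big).
\]
The two logarithms have nonnegative sum, since $s_e^-s_e^+\le w_e^2$. Hence $\phi_e\ge0$. Creating a shortcut leaves $\Phi$ unchanged, and freezing one cannot increase it. Define
\[
\lambda_e^\pm=\frac{\omega_e}{s_e^\pm}\Big(1+p\Big(\frac{\rho_e}{s_e^\pm}\Big)^p\Big),\qquad
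g_e=\frac{c_e}\mu+\lambda_e^+-\lambda_e^-,\qquad
\ell_e=\frac{|c_e|}\mu+\lambda_e^++\lambda_e^- .
\]
Then $g_e=\partial\Phi/\partial x_e$, $|g_e|\le\ell_e$ and $\ell_e\ge\omega_e/s_e$.

\begin{lemma}[Stability]\label{lem:stable}
We have $\partial\phi_e/\partial\rho_e\le2\ell_e$. If $0\le\sigma\le1$ and $\ell_e(|\Delta x_e|+|\Delta\rho_e|)\le\sigma\omega_e/(8p)$, then $g_e$ and $\ell_e$ each change by at most $\sigma\ell_e/2$.
\end{lemma}

\begin{proof}
For all $t\ge0$ we have $pt^{p-1}\le2(1+pt^p)$, as one sees by treating $t\le1/2$ and $t\ge1/2$ separately. With $t=\rho_e/s_e^\pm$ this gives the first claim, and also $\partial\ln\lambda_e^\pm/\partial\rho_e\le2p/s_e^\pm$. Moreover $|\partial\ln\lambda_e^\pm/\partial x_e|\le(p+1)/s_e^\pm$. The hypothesis implies $|\Delta x_e|+|\Delta\rho_e|\le\sigma s_e/(8p)$. So $\ln\lambda_e^\pm$ changes by at most $2\sigma/7$, and $\lambda^\pm_e$ by at most $\sigma\lambda_e^\pm/2$.
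\end{proof}

\section{Maintaining the network}\label{sec:alg}

This section describes a phase, assuming that the network is safe. Lemma~\ref{lem:budget} shows that it always is.

Fix a piece $P\in\cP_i$ and write
\[
\gamma=\gamma_i,\qquad N=r_i^3,\qquad K=K_i=\omega_{i+1}/\omega_i,\qquad Q=Q_i=\lceil\gamma^{106}\rceil K .
\]
Let $H_P$ be the graph of live shortcuts created by $P$. These join vertices of $\partial P$. Let $G_P$ be $P$ itself if $i=0$. Otherwise $G_P$ is the union of the graphs $H_{P'}$ over the children $P'$ of $P$, on the union of their boundaries. Lemma~\ref{lem:size} shows that $G_P\cup H_P$ has at most $N$ edges.

The data structures of $P$ have size $N^{O(1)}$. Since $1.003\cdot\frac{167}{168}<1$, their overhead is $\chi=\gamma^{o(1)}$. As $\log m\le\sqrt\gamma$, we may use the following rule:
\begin{equation}\label{eq:absorb}
\text{any quantity that is $O(\chi\log m)$ is at most $\gamma$.}
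\end{equation}

In a safe network, an original edge has $s_e\ge\rho_e/2\ge m^{-O(1)}$ and $(\rho_e/s_e)^p\le2^p=m^{O(1)}$. So its length lies in $[1/L_0,L_0]$ for some $L_0=m^{O(1)}$. Put $L_{i+1}=r_i^4L_i$, so that $L_{d+1}=m^{O(1)}$. A \emph{scale} is a power of two in $[1/L_0,L_{d+1}]$. There are $O(\log m)$ scales.

Each live edge has \emph{recorded} values $\bg_e,\bl_e$, which are the exact values of $g_e,\ell_e$ at its creation or last refresh. The \emph{$D$-window} of a graph keeps the edges with $\bl_e\le D$. It gives them gradient $\bg_e$ and length $\max(\bl_e,D/N)$. A simple path or cycle of recorded length at most $D$ lies in the window, and its length there is larger by at most $D$.

After scaling by $N^2/D$, the numbers in a window are at most $N^2$. Rounding them to integers changes any ratio by $O(1/N)\ll\gamma^{-51}$, which the slack in the estimates below absorbs. We pad each window to size at least $r_i^{1/4}$, so that its numbers are polynomially bounded in its size.

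\subsection{Refreshing edges}

Flow and load are added along paths in flat forests, and so are stored implicitly. Each copy of an edge $e$ has a counter holding the total absolute amount added to it since the last refresh of $e$. One further counter holds the amounts added to $e$ directly, and the amounts of copies that have left their forest. An edge lies in at most three windows per scale. By \eqref{eq:absorb}, a level-$i$ edge therefore has at most $\gamma_i$ counters.

A \emph{refresh} of a level-$i$ edge $e$ is due when one of its counters reaches $\omega_i\gamma_i^{-53}/\bl_e$. The refresh reads the exact flow and load and resets all counters of $e$. If $e$ is a shortcut with $\phi_e\ge\omega_e$, it is frozen, and we say that it is \emph{retired}. Otherwise its recorded values are updated in all data structures. Due refreshes always take priority.

When no refresh is due, the counters of a level-$i$ edge sum to at most $\omega_i\gamma_i^{-52}/\bl_e$. So Lemma~\ref{lem:stable} gives
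\begin{equation}\label{eq:acc}
|g_e-\bg_e|\le\gamma_i^{-51}\bl_e,\qquad|\ell_e-\bl_e|\le\gamma_i^{-51}\bl_e .
\end{equation}
The \emph{movement} of an operation that adds an amount $\delta$ of flow or load along a walk $W$ is $\delta\,\bl(W)$. Each refresh of a level-$i$ edge uses up at least $\omega_i\gamma_i^{-53}$ of past movement on that edge.

\subsection{Steps}

For each scale $D$, run Theorem~\ref{thm:mrc} on the $D$-window of $G_P\cup H_P$. Let $W$ be its output and $L$ the window length of $W$. If $\bg(W)\le-\gamma^{-50}L$, a step is \emph{available}. The step sends $\omega_i\gamma^{-53}/L$ units around $W$.

\begin{lemma}\label{lem:step}
A step in $P$ has movement at most $\omega_i\gamma^{-53}$ and decreases $\Phi$ by at least $\frac12\omega_i\gamma^{-103}$. If no step is available in $P$, then $\bg(C)\ge-\gamma^{-49}\bl(C)$ for every closed walk $C$ in $G_P\cup H_P$.
\end{lemma}

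\begin{proof}
The movement bound holds because $\bl(W)\le L$. The edges of $W$ have level $i$ or $i+1$. So during the step, the counters of each such edge sum to at most $2\omega_e\gamma^{-52}/\bl_e$. By Lemma~\ref{lem:stable}, $|g_e-\bg_e|\le\gamma^{-51}\bl_e$ throughout. Hence $\Phi$ falls by at least $(\gamma^{-50}-\gamma^{-51})\,\omega_i\gamma^{-53}$.

Now let $C$ be a simple cycle with $\bg(C)<-\gamma^{-49}\bl(C)$. Take the scale $D$ with $\bl(C)\le D<2\bl(C)$. The window length of $C$ is at most $3\bl(C)$. So the output at scale $D$ has ratio at most $-\gamma^{-49}/(3\chi)\le-\gamma^{-50}$, and a step is available.
\end{proof}

\subsection{Candidates}

Next we maintain a list of the boundary pairs that $H_P$ must keep close.

\begin{lemma}\label{lem:cand}
For each scale $D\le2NL_i$, we can maintain a set of pairs of distinct vertices of $\partial P$, called \emph{candidates}, with the following properties.
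\begin{enumerate}
\item Each candidate is joined by a walk in $G_P$ of recorded length at most $\gamma D$, given as a path in a flat forest.
\item Any two vertices of $\partial P$ at recorded distance at most $D$ in $G_P$ are joined by a chain of at most $\gamma$ candidates.
\item Let $U$ be the padded initial size of $G_P$ plus its number of updates. Over all scales, candidates are inserted at most $\gamma^2U$ times, and the total time is at most $\gamma^3U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Run Theorem~\ref{thm:cover} with parameter $3D$ on the $D$-window of $G_P$. Attach a pendant edge of length zero to every copy of a vertex of $\partial P$, and mark its free end.

Maintain a top tree on this forest \cite{AHLT05}. Its clusters are subtrees with at most two boundary vertices. Each cluster is a single edge, or the union of two child clusters that share one vertex. The height is $O(\log N)$, and a forest update changes $O(\log N)$ clusters.

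For each cluster $X$ and each boundary vertex $z$ of $X$, store a marked vertex $\pi(X,z)\in X$ nearest to $z$, if there is one. It can be chosen among the vertices stored at the children of $X$. Whenever two marked vertices are stored at the children of one cluster and have forest distance at most $\gamma D$, the corresponding vertices of $\partial P$ form a candidate. Repeated pairs are kept once. This gives property~1. Each update to $G_P$ changes $O(\chi\log^2m)$ clusters over all scales, amortized, which gives property~3.

For property~2, the two vertices have marked copies $a,a'$ at forest distance $\delta\le3\chi D$. Let $X_0\subset\dots\subset X_k$ be the clusters that contain $a$ but not $a'$. Let $z_j$ be the vertex where the path from $a$ to $a'$ leaves $X_j$, and put $\pi_j=\pi(X_j,z_j)$. Then $\pi_0=a$, and every $\pi_j$ is within $2\delta$ of $a$. Both $\pi_j$ and $\pi_{j+1}$ are stored at children of $X_{j+1}$, and their distance is at most $4\delta\le\gamma D$. Build the same chain from $a'$. The two chains end at vertices stored at the children of the lowest cluster containing both $a$ and $a'$, and these vertices are within $\delta$ of each other. Together they give a chain of $O(\log N)$ candidates.
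\end{proof}

\subsection{Tokens and shortcuts}

For each scale $D\le 2NL_i$, the piece keeps $K+1$ unweighted graphs on $\partial P$. The graphs $T_1,\dots,T_K$ hold unused tokens. The graph $O$ holds the \emph{open} shortcuts of scale $D$. Each graph has an oracle from Theorem~\ref{thm:oracle}.

Two vertices are \emph{near} in one of these graphs if the estimate is at most $\gamma$. The oracle then gives a path of at most $\gamma^2$ edges, which we make simple. Otherwise they are \emph{far}, and their distance exceeds $\gamma/\chi\ge2\log m$. We only ever insert an edge between far vertices. So each graph has girth more than $2\log m$, and hence has $O(|\partial P|)$ edges at all times \cite{ADD93}.

A \emph{witness} for a candidate is a path of live shortcuts joining it. For a candidate of scale $D$ without a witness, the procedure \textsc{Cover} executes the first case that applies.
\begin{enumerate}
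\item \emph{The candidate is near in $O$.} The reported path becomes its witness.
\item \emph{It is far in some $T_j$.} Reserve a token of value $\nu=\omega_i/(\gamma^{11}D)$ along its walk from Lemma~\ref{lem:cand}. Insert the token into $T_j$.
\item \emph{It is near in every $T_j$.} Remove one reported path from each $T_j$, and create a shortcut from these $K$ paths. Insert the shortcut into $O$ and make it the witness.
\end{enumerate}
A call takes at most $K\gamma^4$ time, not counting the resulting refreshes and the updates to windows.

A witness is discarded when its candidate disappears or one of its shortcuts is retired. A retired shortcut leaves $O$. A shortcut that has been used in $Q$ witnesses during its lifetime is \emph{closed}: it leaves $O$ but stays live. A closed shortcut is frozen once no current witness uses it.

\begin{lemma}\label{lem:price}
Reserving a token in $P$ has movement at most $\omega_i\gamma^{-9}$, and increases $\Phi$ by at most $\omega_i\gamma^{-9}$. We call this number the \emph{price} of the token.
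\end{lemma}

\begin{proof}
The movement is at most $4\nu\cdot\gamma D=4\omega_i\gamma^{-10}$. By \eqref{eq:acc} and Lemma~\ref{lem:stable}, $\ell_e\le2\bl_e$ while the load is added. By Lemma~\ref{lem:stable} again, $\Phi$ rises by at most $16\omega_i\gamma^{-10}$.
\end{proof}

\begin{lemma}\label{lem:size}
A live shortcut of scale $D$ in $H_P$ has $D\le\bl_a\le\gamma^{12}D$. All recorded lengths at level $i$ lie in $[1/L_0,L_i]$. The graph $G_P\cup H_P$ has at most $N$ edges.
\end{lemma}

\begin{proof}
The shortcut has $w_a=K\nu=\omega_{i+1}/(\gamma^{11}D)$, so $\bl_a\ge\omega_{i+1}/w_a\ge D$. Since $|c_e|/\mu\le\bl_e$, each token has cost at most $\mu\gamma D$ in absolute value. Hence $|c_a|/\mu\le\gamma^3D$.

When $\bl_a$ was recorded we had $\phi_a<\omega_{i+1}$. This gives $-\ln(1-x_a^2/w_a^2)<1$, so $s_a>w_a/5$. It also gives $\rho_a<s_a$. Therefore
\[
\bl_a\le\gamma^3D+10(1+p)\gamma^{11}D\le\gamma^{12}D .
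\]
As $D\le2NL_i$, this is at most $L_{i+1}$.

At each scale there are at most $|\partial P|^2\le4|P|^2$ candidates. Every live shortcut is open or lies on a witness, so $|H_P|=O(\gamma^3|P|^2)$. Summing the same bound over the children gives $|G_P|=O(\gamma^3|P|^2)$. Finally $\gamma^3r_i^2\ll N$.
\end{proof}

\subsection{The phase}

In any order and in any piece, take an available step or call \textsc{Cover} on a candidate without a witness. After each operation, carry out all resulting updates, refreshes and freezes. Stop when no step is available and every candidate has a witness.

Then compute the circulation $f$ of Lemma~\ref{lem:real}. To do so, process the levels from the top down. At each level, replay the recorded sequence of forest operations, adding the flow of each token where its load was added before. This takes no longer than the phase itself.

\section{Analysis of a phase}\label{sec:analysis}

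\subsection{Counting events}

Consider any initial segment of the phase. Let $\cD$ be the total decrease of $\Phi$ caused by steps and freezes. Let $\cI$ be the total price of all tokens. Put
\[
\Pi=m+\cD+\cI .
\]
Over all pieces of level $i$, let $C_i$, $W_i$, $Y_i$ and $S_i$ count the candidate insertions, witnesses assigned, tokens reserved and shortcuts created. Let $Z_i$ count the retirements among these shortcuts.

\begin{lemma}\label{lem:local}
With $E_i=b_i+Z_i+C_i/Q_i$, we have
\[
W_i\le C_i+Q_iZ_i,\qquad S_i\le\gamma_i^3E_i,\qquad Y_i\le K_i\gamma_i^6E_i .
\]
\end{lemma}

\begin{proof}
A candidate needs a witness only after its insertion, or after a shortcut on its witness is retired. A shortcut lies on at most $Q_i$ witnesses in its lifetime. This gives the first bound.

A witness has at most $\gamma_i^2$ edges. So at most $\gamma_i^2W_i/Q_i\le\gamma_i^2E_i$ shortcuts are ever closed. Every shortcut is still open, or has been closed or retired. By the girth bound, $O(\gamma_ib_i)$ are still open. This gives the second bound.

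Each shortcut uses at most $K_i\gamma_i^2$ tokens. By the girth bound, $O(K_i\gamma_ib_i)$ tokens are unused. This gives the third bound.
\end{proof}

Let $U_i$ be the sum, over all pieces $P$ of level $i$, of the padded initial size of $G_P$ and its number of updates.

\begin{lemma}\label{lem:events}
For every level $i$,
\[
U_i\le\gamma_i^{104}\,\Pi/\omega_i,\qquad C_i\le\gamma_i^{106}\,\Pi/\omega_i,\qquad E_i\le2\Pi/\omega_{i+1}.
\]
\end{lemma}

\begin{proof}
We use induction on $i$. Level-$i$ edges are moved only by steps at levels $i$ and $i-1$, and by tokens at level $i$. By Lemmas~\ref{lem:step} and~\ref{lem:price}, their total movement is at most $2\gamma_i^{50}\cD+\cI$. So they are refreshed at most $2\gamma_i^{103}\Pi/\omega_i$ times.

The only other updates are the creation and freezing of level-$i$ shortcuts. For $i\ge1$, Lemma~\ref{lem:local} and the induction hypothesis bound their number by $2S_{i-1}\le4\gamma_{i-1}^3\Pi/\omega_i$.

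The initial sizes sum to $O(m)$ for $i=0$, and to $b_{i-1}\le m/\omega_i$ for $i\ge1$. Padding adds $(1+m/\sqrt{r_i})\,r_i^{1/4}\le m/\omega_i$. This proves the bound on $U_i$, and Lemma~\ref{lem:cand} then gives the bound on $C_i$.

Finally, $b_i\le m/\omega_{i+1}$ by the definition of a hierarchy. Each retirement lowers $\Phi$ by at least $\omega_{i+1}$, so $Z_i\le\cD/\omega_{i+1}$. By the choice of $Q_i$, we have $C_i/Q_i\le\Pi/\omega_{i+1}$. Adding these gives the bound on $E_i$.
\end{proof}

\begin{lemma}[Budget]\label{lem:budget}
Throughout the phase the network is safe, $\Pi\le3m\gamma_0^2$ and $\Phi\le m\gamma_0$.
\end{lemma}

\begin{proof}
Suppose the network has been safe so far. By Lemmas~\ref{lem:price}, \ref{lem:local} and~\ref{lem:events},
\[
\cI\le\sum_iY_i\,\omega_i\gamma_i^{-9}\le\sum_i2\gamma_i^{-3}\,\Pi\le4\gamma_0^{-3}\,\Pi .
\]
By Lemma~\ref{lem:real}, $c^\top x$ is the cost of a feasible circulation, so $c^\top x-c^\top x^0\ge-\Gamma$. Hence $\Phi\ge-m\gamma_0^2$. The initial potential is $O(m\log m)$, and only tokens increase it. So
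\[
\cD\le O(m\log m)+m\gamma_0^2+\cI .
\]
The two displays give $\Pi\le3m\gamma_0^2$ and $\cI\le m$. Therefore $\Phi\le O(m\log m)+\cI\le m\gamma_0$.

It follows that every live edge has $\phi_e\le m\gamma_0+m\gamma_0^2\le m^2$. Since $p\ge4\log m$, this gives $\rho_e\le\sqrt2\,s_e$. The next operation has movement at most $\omega_e\gamma_0^{-9}$ on any edge $e$ that it touches. As $\ell_e\ge\omega_e/s_e$, it changes $x_e$ and $\rho_e$ by at most $s_e/100$. So the network remains safe.
\end{proof}

\begin{lemma}\label{lem:time}
The phase stops within $\Ot(m)$ time.
\end{lemma}

\begin{proof}
Updates to level-$i$ edges cost $O(\gamma_i^3U_i)$ in total. This includes the work they cause in the windows of level $i-1$. Level $i$ takes at most $2\gamma_i^{103}\Pi/\omega_i$ steps, each in time $\gamma_i$. It calls \textsc{Cover} at most $W_i+Y_i=O(\gamma_i^{106}\Pi/\omega_i)$ times, each in time $K_i\gamma_i^4$. Initializing its oracles costs $O(K_i\gamma_i^2b_i)$.

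Altogether, level $i$ costs $O(\gamma_i^{110}K_i\Pi/\omega_i)$. For $i=0$ this is $\Ot(m)$, because $\gamma_0$ and $K_0=\omega_1$ are polylogarithmic. For $i\ge1$ we have $K_i\le2\gamma_i^{150}$ and $\omega_i\ge\gamma_i^{300}$, so the cost is $O(\Pi)$. There are $O(\log\log m)$ levels.
\end{proof}

\subsection{The certificate}

\begin{lemma}\label{lem:cert}
When the phase stops, every closed walk $C$ of live level-$i$ edges satisfies $\bg(C)\ge-\gamma_i^{-33}\bl(C)$.
\end{lemma}

\begin{proof}
We use downward induction on $i$, and write $\gamma=\gamma_i$. We may assume that $C$ is a simple cycle. If $C$ lies in one graph $G_P$, the claim follows from Lemma~\ref{lem:step}. This covers the case $i=d$.

Otherwise, cut $C$ into paths $R_1,\dots,R_k$, each lying in some $G_P$ and joining two vertices of $\partial P$. For the path $R_j$, take the scale $D$ with $\bl(R_j)\le D<2\bl(R_j)$. Its ends are joined by at most $\gamma$ candidates of scale $D$. Each has a witness of at most $\gamma^2$ shortcuts, and each shortcut has recorded length at most $\gamma^{12}D$. So $H_P$ contains a walk $R_j'$ with the same ends and with $\bl(R_j')\le2\gamma^{15}\bl(R_j)$.

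Lemma~\ref{lem:step}, applied to $R_j$ followed by the reverse of $R_j'$, gives
\[
\bg(R_j)-\bg(R_j')\ge-3\gamma^{-34}\bl(R_j).
\]
The walks $R_j'$ together form a closed walk at level $i+1$. By induction, and because $\gamma_{i+1}^{-33}\le\gamma^{-49}$,
\[
\sum_j\bg(R_j')\ge-2\gamma^{-34}\bl(C).
\]
Hence $\bg(C)\ge-5\gamma^{-34}\bl(C)\ge-\gamma^{-33}\bl(C)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:phase}}

Run the phase, and let $f$ be the realized circulation. Put $\Delta=(c^\top x^0-c^\top f)/\mu$. Then $\gap(f,c)=\Gamma-\mu\Delta$. By Lemma~\ref{lem:budget},
\[
0\le\sum_{e\text{ live}}\phi_e\le m\gamma_0+\Delta .
\]
If $\Delta\ge m\gamma_0$, then $\gap(f,c)\le(1-1/\gamma_0)\Gamma$, and we return $c'=c$.

Otherwise $\sum_e\phi_e\le2m\gamma_0$. Also $\Delta\ge-m\gamma_0$, so $\gap(f,c)\le2\Gamma$. Give the two directions of each original edge the weights $\pm\bg_e+\bl_e/100$. By Lemma~\ref{lem:cert} there is no negative cycle. Scale the weights by $m^{O(1)}$, round them up, and compute shortest paths. Together with \eqref{eq:acc}, this gives potentials $y$ such that
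\[
|g_e-(By)_e|\le\eta\,\ell_e\quad\text{for all original edges, where }\eta=1/50 .
\]
Return $c'=c-(1-\eta)\mu By$.

Write $g_e-(By)_e=\theta_e\ell_e$ with $|\theta_e|\le\eta$. Substituting the definitions of $g_e$ and $\ell_e$ gives
\[
\frac{c'_e}\mu=(1-\eta)(1+\theta_e)\lambda_e^--(1-\eta)(1-\theta_e)\lambda_e^++t_e\frac{c_e}\mu,
\]
where $t_e=\eta+(1-\eta)\theta_e\operatorname{sign}(c_e)\in[0,2\eta]$. The first two coefficients lie in $[0,1]$. This already gives the bound on $\|c'\|_\infty$.

The contribution of an edge to the gap is a sublinear function of its cost. By Lemma~\ref{lem:real}, $f_e\le\frac32s_e^-$ and $u_e-f_e\le\frac32s_e^+$. Moreover $\lambda_e^-s_e^-+\lambda_e^+s_e^+\le2+p\phi_e$. Therefore
\[
\gap(f,c')\le\tfrac32\mu\sum_e(2+p\phi_e)+2\eta\gap(f,c)
\le\frac{3+3p\gamma_0}{\gamma_0^2}\,\Gamma+\frac{4\Gamma}{50}\le\frac\Gamma2 .
\]
The running time follows from Lemma~\ref{lem:time}. \qed

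\section{Large costs and capacities}\label{sec:large}

We now prove Theorem~\ref{thm:large}. Scaling costs and capacities separately would lose a factor $\log^2M$. Instead we follow a central path, along which each edge matters at only one scale of flow values.

\subsection{The central path}

Assume $u_e\ge1$, and put flow $u_e/2$ on every edge. Add a new vertex. Repair the imbalance at each vertex by one edge to or from the new vertex. Give this edge cost $3mM$, and capacity equal to twice its flow. If the original problem is feasible, optimal flows avoid the new edges.

Assign the new edge at $v$ to the pieces of some edge at $v$. Pieces grow by a factor of at most $3$, and each boundary gains at most one vertex. So now $b_i\le2m/(5\omega_{i+1})$.

Let $\beta$ be the piecewise linear function that agrees with $-\log z$ at the powers of two. On flows meeting the demands, define
\[
\Psi_\mu(x)=\frac{c^\top x}\mu+\sum_e\big(\beta(x_e)+\beta(u_e-x_e)\big).
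\]
Let $x^\mu$ be a minimizer. Call $x$ \emph{$\mu$-centered} if $\Psi_\mu(x)\le\Psi_\mu(x^\mu)+1$. The starting flow minimizes every barrier term, so it is $\mu$-centered for some $\mu=(mM)^{O(1)}$.

Let $z_k(x)$ range over the at most $2m$ slacks $x_e$ and $u_e-x_e$. Optimality of $x^\mu$ gives potentials $y$ and multipliers $\zeta_k\in-\partial\beta(z_k(x^\mu))$ with $c_e/\mu-(By)_e=\zeta_e^--\zeta_e^+$. These satisfy $1\le\zeta_kz_k(x^\mu)\le2$. For every feasible $x$,
\begin{equation}\label{eq:kkt}
c^\top(x-x^\mu)/\mu=\sum_k\zeta_k\big(z_k(x)-z_k(x^\mu)\big).
\end{equation}
This has three consequences.
\begin{enumerate}
\item[(a)] The cost of $x^\mu$ is within $4m\mu$ of optimal.
\item[(b)] The difference $\Psi_\mu(x)-\Psi_\mu(x^\mu)$ is a sum of nonnegative terms, one for each slack. With $t=z_k(x)/z_k(x^\mu)$, the term is $\Theta(t)-\log t\pm O(1)$. So the slacks of a $\mu$-centered flow are within a constant factor of those of $x^\mu$. Its cost is within $O(m\mu)$ of optimal.
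\item[(c)] By (a), and by \eqref{eq:kkt} for both $\mu$ and $\mu/2$, the slacks of $x^\mu$ and $x^{\mu/2}$ are within a factor $12m$ of each other.
\end{enumerate}
It suffices to turn a $\mu$-centered flow into a $(\mu/2)$-centered one. After $O(\log(mM))$ halvings, (b) lets us round to an optimal flow \cite{KP15}.

\subsection{Halving $\mu$}

Let $\hat x$ be $\mu$-centered, and let $s_e$ be the smaller slack of $e$ at $\hat x$. Write $\Psi=\Psi_{\mu/2}$ and $x^*=x^{\mu/2}$. By (b) and (c), $\Psi(\hat x)-\Psi(x^*)\le m^{O(1)}$. Also $x_e^*$ lies in the interval $I_e$ of values that are within $m^2s_e$ of $\hat x_e$ and have both slacks at least $s_e/m^2$.

Take a maximum spanning forest for the weights $s_e$, and pass to equivalent costs that vanish on it. The potentials above satisfy $|c_e/\mu-(By)_e|=O(1/s_e)$. Summing this around fundamental cycles shows that the new costs are $O(m\mu/s_e)$. So on $I_e$, and within distance $s_e/(2m^2)$ of it, the term of $\Psi$ for $e$ has $O(\log m)$ linear parts, each of slope $O(m^2/s_e)$.

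Let $R=m^{10}$. For an integer $j$, form a minor $G_j$ by deleting the edges with $s_e<R^{j-1}$ and contracting those with $s_e\ge R^{j+2}$. Fix a residue modulo $3$. The minors $G_j$ with $j$ in that class have disjoint edge sets. Let $G'$ be the disjoint union of their blocks, that is, their 2-connected components. Circulations decompose over blocks, and loops can be optimized directly.

Start from $x=\hat x$. In one iteration, for each of the three residues, minimize the sum of the edge terms of $\Psi(x+\xi)$ over circulations $\xi$ in $G'$. We require that $x_e+\xi_e$ lie in the convex hull of $I_e\cup\{x_e\}$, and that $|\xi_e|\le mR^{j+1}$ on $G_j$. Extend $\xi$ to a circulation of the whole graph along the spanning forest. Apply the best of the three results.

The extension adds at most
\[
\sum_{j:\,R^{j+2}\le s_e}m^2R^{j+1}\le2m^2s_e/R
\]
to the flow on a forest edge $e$. This changes $\Psi$ by $O(m^{-5})$ in total. Over $O(\log m)$ iterations, it keeps $x_e$ within $s_e/(2m^2)$ of $I_e$.

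To bound the progress, decompose $x^*-x$ into at most $m$ cycles that agree with it in sign. Let $\xi^j$ be the sum of the cycles whose amount lies in $[R^j,R^{j+1})$. Every edge of such a cycle has $3m^2s_e\ge R^j$, and so is not deleted in $G_j$. Hence $\xi^j$ restricts to a feasible circulation of $G_j$. Ignoring contracted edges changes the values by $O(m^{-5})$ in total, by the same estimate as above. By convexity,
\[
\sum_j\big(\Psi(x)-\Psi(x+\xi^j)\big)\ge\Psi(x)-\Psi(x^*).
\]
So some residue gains a third of $\Psi(x)-\Psi(x^*)$, up to an error of $O(m^{-5})$.

Each minimization becomes a min-cost circulation problem once we replace an edge by $O(\log m)$ arcs, one for each linear part. On $G_j$, measure flow in units of $R^{j-2}$. Capacities are then at most $mR^3$, and the cost of one unit is $O(m^2/R)$. Round capacities down to integers, and round unit costs to multiples of $R^{-5}$. The first rounding forces us to cancel $O(m\log m)$ units of cycle flow, at cost $O(m^4\log m/R)$. The second changes any objective value by $O(m^2\log m/R^2)$. After multiplying the costs by $R^5$, all data are polynomially bounded integers.

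Thus each iteration multiplies $\Psi(x)-\Psi(x^*)$ by at most $2/3$, up to an error of $O(m^{-5})$. After $O(\log m)$ iterations, $x$ is $(\mu/2)$-centered.

\subsection{A hierarchy for the minors}

For a piece $P$, let $P'$ be the set of its edges that appear in $G'$. We claim that $|\partial P'|\le2|\partial P|$.

Each vertex of $\partial P'$ is a contracted connected set that meets both an edge of $P$ and an edge outside $P$. So it contains a vertex of $\partial P$. Consider a connected component of $P'$ inside one block, with $t\ge1$ boundary vertices. A block has no cut vertex, so $t\ge2$.

Now pass through the minors in decreasing order of $j$, contracting these components one at a time. This is consistent with the construction, because all edges of $G_j$ are contracted in $G_{j-3}$. Components within one block are vertex-disjoint. Contractions in other blocks of $G_j$ never identify two vertices of this block. So each contraction reduces the number of contracted sets meeting $\partial P$ by at least $t-1\ge t/2$. Summing over all components proves the claim.

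The boundaries at level $i$ therefore sum to at most $4m/(5\omega_{i+1})$. Because the original hierarchy is roomy, replacing each edge by $O(\log m)$ arcs leaves at most $r_i$ edges per piece and at most $m$ edges overall. The minors, their blocks and the extension along the forest all take $\Ot(m)$ time, using sorting and union-find. This proves Theorem~\ref{thm:large}. \qed

\section{Hierarchies for separable and dense graphs}\label{sec:hier}

\begin{proof}[Proof of Lemma~\ref{lem:hier}]
Write $t_i=r_i/\log^2m$, and note that $t_i\ge\sqrt{r_i}$.

\emph{Separable graphs.} Take $m=\lceil2|E|\log^2|E|\rceil$. Split the graph recursively until all parts have at most $t_0$ edges. The recursion has depth $O(\log m)$, so by convexity it takes $\Ot(|E|+T(|E|))$ time. Let $\cP_i$ consist of the maximal parts with at most $t_i$ edges. Unless it is all of $E$, such a part has at least $(1-b)t_i$ edges. So $|\cP_i|\le1+O(|E|/t_i)\le1+m/\sqrt{r_i}$.

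Splitting a part with $k>t_i$ edges duplicates $O(k/2^{(\log t_i)^{0.999}})$ vertices. Each edge takes part in $O(\log m)$ splits. Since $b_i$ is at most twice the number of duplications,
\[
b_i=O\big(|E|\log m\,/\,2^{(\log t_i)^{0.999}}\big).
\]
Now $(\log t_i)^{0.999}\ge\frac12(\log\gamma_i)^{1.001}$. So the denominator exceeds any fixed power of $\gamma_i$, and $b_i\le m/(5\omega_{i+1})$.

\emph{Dense graphs.} Take $m=\lceil8n^2\log^2n\rceil$. For $i<d$, let $h_i$ be the largest power of two with $h_i^2\le t_i$. Divide the vertices into consecutive groups of size $h_i$. A piece consists of all edges from one group to another group, or to the same group. These partitions are nested. Each piece has at most $t_i$ edges and $2h_i$ vertices, and there are $\lceil n/h_i\rceil^2\le 1+m/\sqrt{r_i}$ pieces. Therefore
\[
b_i=O(n^2/h_i+h_i)\le m/(5\omega_{i+1}). \qedhere
\]
\end{proof}

\end{document}
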